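\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}

\title[Probabilistic Shellsort networks]{Probabilistic Shellsort networks of almost logarithmic depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, with a suitable sequence of gaps, comb sort, shaker sort and brick sort all sort a random permutation of size $n$ in $O(\log n\,(\log\log n)^5)$ passes with high probability. The previous bound was Pratt's $O(\log^2 n)$, and $\Omega(\log n)$ passes are necessary. Our gaps are built from products of small primes, so that sorting acts on binary words as an averaging followed by a rounding. We prove that the rounding errors cancel like independent variables.
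\end{abstract}

\maketitle

\section{Introduction}

Shellsort sorts an array by sorting its subsequences of step $d$, for a succession of gaps $d$. Several classical variants do only a linear amount of work for each gap.

Number the positions $0,\dots,n-1$, and let $[x,y]$ be the comparator that puts the entries at positions $x<y$ in increasing order. A \emph{$d$-pass} is a sequence of comparators $[x,x+d]$ in which every $x$ with $0\le x<n-d$ occurs at least once.
\begin{itemize}
\item \emph{Comb sort}, due to Dobosiewicz \cite{Dob}, applies them from left to right.
\item \emph{Shaker sort}, due to Incerpi and Sedgewick \cite{IS87}, applies them from left to right and then from right to left.
\item \emph{Brick sort} \cite{Sed} applies those with $\lfloor x/d\rfloor$ even and then the others, so that a pass has depth two.
\end{itemize}
A final insertion sort removes any remaining inversions.

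In experiments, few passes suffice on random inputs. These methods were therefore proposed as \emph{probabilistic sorting networks}, that is, networks that sort almost every permutation; see \cite{IS87} and Sedgewick's survey \cite{Sed}. The problem is to find how many passes they need. Counting gives the lower bound $\Omega(\log n)$, and Brejov\'a \cite{Bre} gave lower bounds on the average time when there are fewer passes. To our knowledge, the best upper bound has been the one that holds for all inputs \cite{Pratt}.

\begin{Theorem}[Pratt]
Passes with the $O(\log^2 n)$ gaps $2^i3^j<n$, taken in decreasing order, sort every permutation.
\end{Theorem}

In the worst case this is nearly optimal \cite{Poo,PS}. Logarithmic depth has been reached with other wirings, by Leighton and Plaxton \cite{LP} with butterflies and by Goodrich \cite{Goo} with random matchings. Du and Wan \cite{DW} recently proved that Shellsort itself can run in average time $O(n\log n)$. Their passes are complete insertion sorts, and the bound concerns their expected cost. We prove that the exponent $2$ in Pratt's bound drops to $1$ on random inputs.

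\begin{Theorem}\label{thm:main}
For every large $n$ there is a sequence of $O(\log n\,(\log\log n)^5)$ gaps such that any passes with these gaps sort a uniformly random permutation of size $n$ with probability at least $1-\exp(-\sqrt{\log n})$.
\end{Theorem}

\begin{Corollary}\label{cor:main}
With these gaps, comb sort, shaker sort and brick sort run in average time $O(n\log n\,(\log\log n)^5)$. The optimal average time of each of them is thus $n(\log n)^{1+o(1)}$.
\end{Corollary}

This determines the number of passes up to a power of $\log\log n$. We do not reach $O(\log n)$. Our gaps depend on $n$ and are not monotone, as is also allowed in \cite{PS}.

Section~\ref{sec:back} collects the facts we need about passes and sums of Bernoulli variables, and Section~\ref{sec:gaps} defines the gaps. In Section~\ref{sec:round} we reduce the theorem to a bound on sums of rounding errors. There are two difficulties. Keys of small rank behave for a long time like a sparse set of particles; this phase is treated in Section~\ref{sec:sparse}. Later, every entry depends on the whole input, and Section~\ref{sec:renew} shows that independent fair coins can still be recovered from the array. The proof is completed in Section~\ref{sec:end}.

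\section{Background}\label{sec:back}

Throughout, $n$ is large, $L=\lceil\log n\rceil$ and $\Lambda=\log L$. A quantity is \emph{negligible} if it is $n^{-\omega(1)}$, uniformly in all other parameters. An event holds \emph{overwhelmingly} if it fails with negligible probability.

\subsection{Passes and binary words}

The \emph{$z$-th projection} of a permutation is the binary word obtained by replacing its $z$ smallest keys by $0$ and the others by $1$. Comparators commute with projections, and a permutation is sorted exactly when all its projections are. We extend a binary word to $\mathbb Z$ by zeros on the left and ones on the right.

An \emph{$h$-column} is a residue class modulo $h$. To \emph{$h$-sort} a word is to sort each of its $h$-columns. We use Pratt's argument in the following form.

\begin{Lemma}\label{lem:pratt}
Suppose that a binary word has no inversion between positions more than $mh$ apart, where $m\ge2$. Then passes with the $O(\log^2m)$ gaps $2^i3^jh\le mh$, in decreasing order, have the same effect as $h$-sorting it.
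\end{Lemma}

\begin{proof}
The word is $d$-sorted for all $d>mh$, and $d$-sorting preserves $d'$-sortedness \cite[\S5.2.1]{Knuth}. If a binary word is $2d$-sorted and $3d$-sorted, each $d$-column has at most one inversion, between adjacent entries. Any $d$-pass then $d$-sorts it. The result follows by induction, since all the gaps are multiples of $h$.
\end{proof}

\subsection{Bernoulli sums}

A \emph{Bernoulli sum} is a variable distributed as an integer plus a finite sum of independent Bernoulli variables. The next result is from \cite[Section 4]{GLP}.

\begin{Theorem}[Ghosh, Liggett and Pemantle]\label{thm:glp}
If $X$ is a Bernoulli sum and $a$ is a positive integer, then $\lfloor X/a\rfloor$ is a Bernoulli sum. Hence so is $\lceil X/a\rceil$.
\end{Theorem}

\begin{Lemma}\label{lem:bern}
Let $X$ be a Bernoulli sum of variance $\sigma^2$.
\begin{enumerate}[label=(\alph*)]
\item If $a\le n$ and $\sigma\ge aL$, then $X$ is uniform modulo $a$ up to a negligible error.
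\item $|\Prob(X=k)-\Prob(X=k+1)|=O(\sigma^{-2})$.
\item If $X'$ is an independent copy of $X$, then $\Prob(X\ne X')=\Omega(\min(\sigma^2,1))$.
\item If $X\ge0$, then $\Prob(X\ge m)\le(\E X)^m/m!$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first three statements follow by Fourier inversion from $|\E e^{i\theta X}|\le\exp(-2\sigma^2\sin^2(\theta/2))$. The last is a union bound.
\end{proof}

We also use Bernstein's inequality. If a sum of independent variables, each of absolute value at most $B$, has variance $\sigma^2$, then it is overwhelmingly within $L\sigma+L^2B$ of its mean.

\section{The gap sequence}\label{sec:gaps}

\subsection{Description}

We define integers $h_0>h_1>\dots>h_T$. The network will carry out the corresponding $h_t$-sorts by means of Lemma~\ref{lem:pratt}. As in \cite{IS85}, consecutive terms have large common factors.

By Chebyshev's estimate and the pigeonhole principle, there is an integer $P\in[L^{1000},2L^{1000}]$ such that the set $\mathcal Q$ of primes in $[P,P(1+L^{-2})]$ has at least $L^{997}$ elements. A product of $i\le L$ of these primes is $(1+o(1))P^i$. The letter $K$ denotes a quantity of the form
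\[
K=P^{O(\Lambda^2)}=\exp(O(\Lambda^3)),
\]
where the implied constant may change from one occurrence to the next.

Define $\ell_0$ by $P\le n/P^{\ell_0}<P^2$, and put $\ell_t=\ell_0-t$. The integer $h_t$ is a product of $\ell_t$ distinct primes of $\mathcal Q$. Step $t$ leads from time $t-1$ to time $t$, and is of one of two kinds.
\begin{itemize}
\item A \emph{merge} $\mathsf m$ removes one prime.
\item A \emph{mix} $\mathsf x$ removes three primes and adds two that have not been used before. These two are \emph{born} at time $t$.
\end{itemize}
The primes of $h_0$ count as born at time $-\infty$. We write $h_t=h_{t-1}a_t/b_t$, where $a_t$ and $b_t$ are the products of the primes added and removed.

The order of the steps is given by the words
\[
S_k=\mathsf x^{9(k+1)}\mathsf m^{9(k+1)},\qquad W_0=\emptyset,\qquad W_{k+1}=W_kS_kW_k .
\]
For example, $W_3=S_0S_1S_0S_2S_0S_1S_0$. One checks that $|W_kS_k|=18(2^{k+1}-1)$.

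The steps are grouped into \emph{rounds}. The round beginning at time $t$ is $\mathsf m^{9(\kappa+1)}W_\kappa$, where $\kappa$ is maximal with $2^\kappa\le10^{-4}\ell_t$. Its length lies between $10^{-5}\ell_t$ and $\ell_t/250$. We stop at the first end of a round, $T$, at which $\ell_T<\sqrt L$.

A \emph{run of order $k$} is the factor $\mathsf m^{9(k+1)}$ that ends a copy of $S_k$, or that opens a round with $\kappa=k$. All orders are $O(\Lambda)$. Each copy of $S_k$ is preceded by a copy of $W_k$, which is preceded by a run of order greater than $k$. For a step $s$ of this $S_k$, let $p(s)$ be the time at which that run ends.

Let $\eta_t$ be the number of merges minus the number of mixes up to time $t$. Then
\begin{equation}\label{eq:p}
s-p(s)\le36\cdot2^k,\qquad \eta_t\ge\eta_{p(s)}-9(k+1)\quad\text{for }p(s)\le t\le s.
\end{equation}
While $\ell_t$ decreases by a bounded factor, there are $O(1)$ rounds, so $\eta_t$ varies by $O(\Lambda)$.

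It remains to say which primes are removed. A prime born at time $s$, in a copy of $S_k$, gets the \emph{label} $s-200\cdot2^k$. This label is at least $s-\ell_s/90$. The primes of $h_0$ have label $-\infty$. Step $t$ removes the primes of $h_{t-1}$ with the smallest labels, with ties broken in a fixed order.

\begin{Lemma}\label{lem:queue}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $v$, only $O(\Lambda^2)$ primes born after time $v$ have label at most $v$.
\item A prime born at time $s\ge1$ divides $h_t$ for $s\le t\le s+\ell_s/4$.
\item If $s\le t$ and $g=\gcd(h_s,h_t)>1$, then $gh_s\le Kh_t^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) If such a prime comes from a copy of $S_k$, it is born in $(v,v+200\cdot2^k]$. This interval meets $O(1)$ copies of $S_k$, each with $18(k+1)$ births. Now sum over $k$.

(ii) At least $0.9\,\ell_s$ primes of $h_s$ have a smaller label, and a step removes at most three primes.

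(iii) Since a prime of $h_s$ survives, every prime removed during $(s,t]$ has label at most $s$. By (i), all but $O(\Lambda^2)$ of them divide $h_s$. Their number is $2(t-s)-(\eta_t-\eta_s)$. The first $0.6\,\ell_s$ steps after $s$ would remove more than $1.1\,\ell_s$ primes, so $t-s\le0.6\,\ell_s$. Hence $h_s/g$ has $2(t-s)+O(\Lambda^2)$ prime factors, which gives the claim.
\end{proof}

We call two times $p\le t$ \emph{close} if $t-p\le\ell_p/100$. Times within two consecutive rounds are close. By (ii), if $p$ and $t$ are close, every prime removed during $(p,t]$ divides $h_p$.

\subsection{Choice of the primes}

A \emph{route} from time $s$ to time $t$ is a sequence $c_s,\dots,c_t$ with $0\le c_i<h_i$ and
\[
c_i\equiv c_{i-1}+m_ih_{i-1}\pmod{h_i},\qquad 0\le m_i<L^2 .
\]
It lists the successive columns of a key that stays among the first $L^2$ entries of its column.

\begin{Lemma}\label{lem:routes}
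For two routes from $s$ to $t$ with the same origin, the difference of the ends takes at most $(5L^2)^{t-s}$ values. Moreover, the primes can be chosen so that the following holds whenever $t-s\le10\,\ell_t$. If the two ends are congruent modulo every prime born in
\[
J=\bigl(\max(s,\,t-\ell_t/10),\;t\bigr],
\]
then they are equal.
\end{Lemma}

\begin{proof}
Put $d_i=c_i-c_i'$ and $e_i=m_i-m'_i$. Then $d_s=0$, and $d_i$ is determined by $d_{i-1}$, by $e_i$ and by a sign. There are at most $5L^2$ such options at each step. This proves the first statement.

Suppose that the ends are congruent as stated. A prime $q$ born at a time $i\in J$ divides $h_i,\dots,h_t$ by Lemma~\ref{lem:queue}(ii). Therefore
\begin{equation}\label{eq:div}
q\mid d_{i-1}+e_ih_{i-1}.
\end{equation}
If $d_{i-1}=0$ for some $i\in J$, then $d_i=0$. This is automatic for a merge, and for a mix \eqref{eq:div} forces $e_i=0$. So if the ends differ, then $d_{i-1}\ne0$ for all $i\in J$. In that case $s+1\notin J$, and at least $\ell_t/11$ primes are born in $J$.

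Now draw the primes from $\mathcal Q$ at random without replacement, in order of birth, and fix a sequence of options. When $d_{i-1}\neq0$, the integer in \eqref{eq:div} is nonzero, is determined by the earlier primes, and has at most $L$ prime factors in $\mathcal Q$. The options therefore give a counterexample with probability at most $(2L^{-996})^{\ell_t/11}\le L^{-90\ell_t}$. A union bound over $s$, $t$ and the at most $(5L^2)^{10\ell_t}$ sequences of options ends the proof.
\end{proof}

We fix such a choice of primes.

\section{Rounding errors}\label{sec:round}

Fix an integer $z$ with $h_T\le z\le n/2$, and put $\tau=z/n$. Take a binary word whose $n$ letters are independent, each equal to $0$ with probability $\tau$. Let $Z$ be its number of zeros, and let $f_t$ be the result of its $h_0$-, $\dots$, $h_t$-sorts.

\begin{Proposition}\label{prop:main}
With probability $1-O(z^{-8})$, either $Z\ne z$, or every $f_t$ agrees with the sorted word outside $[z-Kh_t,\,z+Kh_t]$.
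\end{Proposition}

The results of the introduction follow from this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Fix $K$ as in the proposition. We concatenate the gaps of Lemma~\ref{lem:pratt} for
\[
(h,m)=(h_0,P^2),\ (h_1,4KP),\ \dots,\ (h_T,4KP),\ (1,2Kh_T).
\]
Since $T=O(L/\Lambda)$, $\log K=O(\Lambda^3)$ and $\log h_T=\Theta(\Lambda\sqrt L)$, there are $O(L\Lambda^5)$ gaps.

Given $Z=z$, our word is the $z$-th projection of a uniform permutation, and $\Prob(Z=z)=\Omega(z^{-1/2})$. So, with probability $1-O(z^{-7})$, this projection satisfies the conclusion of the proposition. By Lemma~\ref{lem:pratt}, the passes then produce $f_0,\dots,f_T$ and finally the sorted word.

Suppose that this happens for $z=h_T$. Before the last group of passes, every earlier projection then has all its zeros in $[0,2Kh_T]$, so it is sorted as well. The projections with $z>n/2$ are symmetric, because reversing and complementing a word commutes with $h$-sorting. The total probability of failure is $O(h_T^{-6})$, which proves the theorem.

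With probability $1-O(n^{-3})$, all projections with $\sqrt n\le z\le n-\sqrt n$ are sorted, and then $O(n)$ inversions remain. The final insertion sort therefore takes average time $O(n)$.
\end{proof}

For an $h$-sorted word $f$ and $x\in\mathbb Z$, put
\[
N(x)=\min\{i\in\mathbb Z: f(x+ih)=1\},\qquad Y(x)=x+hN(x)-z-\tfrac{h-1}2 .
\]
Then $N(x+h)=N(x)-1$, and for $0\le x<h$ the number $N(x)$ counts the zeros of the array in column $x$. The function $Y$ is $h$-periodic, with mean $Z-z$. The first $1$ of a column is at position $z+Y(x)+\frac{h-1}2$, so our task is to bound $Y$. We write $N_t,Y_t$ for the functions attached to $f_t$.

For a periodic function $F$, let $\Pi_gF(x)$ be its average over the class of $x$ modulo $g$. One has $\Pi_g\Pi_{g'}=\Pi_{\gcd(g,g')}$. Put $\psi_a(N)=\lceil N/a\rceil-N/a-\frac{a-1}{2a}$. This function is $a$-periodic, has mean zero, and is at most $1/2$ in absolute value.

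\begin{Lemma}\label{lem:rec}
Let $ah=bh'$ with $a,b$ coprime. If an $h$-sorted word is $h'$-sorted, the new functions are
\begin{align}
N'(x)&=\sum_{i=0}^{b-1}\Bigl\lceil \frac{N(x+ih')}a\Bigr\rceil,\label{eq:N}\\
Y'&=\Pi_{h'}Y+h'\varepsilon,\qquad\text{where}\quad \varepsilon(x)=\sum_{i=0}^{b-1}\psi_a\bigl(N(x+ih')\bigr).\label{eq:Y}
\end{align}
Moreover, $\Pi_{h'/a}\,\varepsilon=0$.
\end{Lemma}

\begin{proof}
In the $h'$-column of $x$, count the zeros at positions $\ge x$ minus the ones at positions $<x$. Sorting preserves this number, which is $N'(x)$ afterwards. The column is the union of the $ah$-columns of the points $x+ih'$, and these contribute the terms of \eqref{eq:N}.

The points $x+ih'$ represent the $h$-columns congruent to $x$ modulo $\gcd(h,h')$. Substituting the definitions in \eqref{eq:N} thus gives \eqref{eq:Y}. Finally, when $\varepsilon$ is summed over the points $x+kh'/a$ with $0\le k<a$, each of these $h$-columns contributes $\psi_a$ at $a$ consecutive integers.
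\end{proof}

For example, $010010$ is $3$-sorted, with $N(0)=N(2)=2$ and $N(4)=-1$. For $h'=2$ we get $N'(0)=1+1+0$, the number of zeros at even positions.

Write $\varepsilon_t$ for the error of step $t$. Iterating \eqref{eq:Y}, we obtain for $j\le t$
\begin{equation}\label{eq:sum}
Y_t=\Pi_{\gcd(h_j,h_t)}Y_j+\sum_{j<s\le t}h_s\,\Pi_{\gcd(h_s,h_t)}\,\varepsilon_s .
\end{equation}
Expansions of this kind are standard in discrete load balancing \cite{RSW}. When the rounding is decided by fresh random bits, the errors can be bounded by concentration \cite{SS}. Here the rounding is deterministic, and the randomness has to come from the input.

Call the $b_t$ columns $x+ih_t$ at time $t-1$ the \emph{children} of the column $x$ at time $t$.

\begin{Remark}\label{rem:tree}
Let $p<t$ be close. By \eqref{eq:N}, $N_t(x)$ and $\varepsilon_t(x)$ depend only on the columns at time $p$ that are congruent to $x$ modulo $\gcd(h_p,h_t)$. The children of a column depend on disjoint sets of these, because they are distinct modulo $b_t$ and $b_t\mid\gcd(h_p,h_{t-1})$.
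\end{Remark}

Expectations are controlled by a monotonicity property.

\begin{Lemma}\label{lem:mono}
The function $\rho_t(x)=\Prob(f_t(x)=0)$ is nonincreasing. Consequently:
\begin{enumerate}[label=(\roman*)]
\item $|\E\,\Pi_gY_t(x)|\le g$ for all $g$ and $x$;
\item the standard deviations of the $N_t(x)$, $x\in\mathbb Z$, differ by at most $1$;
\item for all $c$ and $k$, $\displaystyle\sum_{x\equiv c\ (h_{t+1})}\Prob(N_t(x)=k)=h_t/h_{t+1}+O(1)$;
\item for all $c$, $\displaystyle\sum_{x\equiv c\ (h_{t+1})}\rho_t(x)(1-\rho_t(x))\ge\frac1{h_{t+1}}\sum_{x}\rho_t(x)(1-\rho_t(x))-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The extended input has independent letters, whose probabilities of being $0$ are nonincreasing. It is thus stochastically dominated by its translate by one place to the left. An $h$-sort is monotone and commutes with translations, which gives the first assertion.

It follows that $N_t(x)$ is stochastically nonincreasing in $x$. As $N_t(x+h_t)=N_t(x)-1$, any two of these variables within one period can be coupled so that they differ by at most $1$. This gives (ii). It also gives (i) for $g=h_t$, since $\E Y_t$ has mean zero. For (i) in general, we may assume that $g\mid h_t$ and apply the same argument after a further $g$-sort, which replaces $Y_t$ by $\Pi_gY_t$.

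For (iii), write $\rho_t(x)=\Prob(\zeta>x)$ for a random integer $\zeta$. The sum is the expected number of points of the progression in a random interval of length $h_t$. Finally, (iv) holds because $\rho_t(1-\rho_t)$ is unimodal and at most $1/4$.
\end{proof}

\section{The sparse phase}\label{sec:sparse}

Put $\delta_t=z/h_t$. From now on, $j$ is the first time at which $\delta_j>P^{-1/2}$, and $r$ is the first time at which $h_r\le z^{10}$. Then $r\le j\le T$ and $j-r\le10\,\ell_j$. Also $r<j$ unless $j=0$.

The \emph{default columns} of an input position $x$ are $c_0=x\bmod h_0$ and $c_t=c_{t-1}\bmod h_t$. They are the successive positions of a zero that meets no other zero. Each column at time $t$ is the default column of $(1+o(1))n/h_t$ positions.

For $r\le i\le j$ we define a process $\mathcal R_i$. At time $i$, put each zero of the input in its default column and sort the columns. Then continue with the sorts as before, with one change: just before each mix $t\le j$, the zeros at positions $\ge L^2h_{t-1}$ are turned into ones.

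Up to time $j$, the zeros of $\mathcal R_i$ follow routes. A column at a time $t\le j$ therefore depends only on the input positions whose default column at time $i$ is joined to it by a route.

\begin{Lemma}\label{lem:model}
The process $\mathcal R_r$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $r<t\le j+\ell_j/100$, the children of a column at time $t$ depend on disjoint sets of input positions, and $N_t(x)$ is a Bernoulli sum.
\item For $r\le t\le j$ and $0\le c<h_t$, one has $\E N_t(c)=(1+o(1))\delta_t$. Moreover, $\Var N_j(c)\ge P^{-1/2}/3$.
\item With probability $1-O(z^{-8})$, the process coincides with $(f_t)_{t\ge r}$, and the zeros of the array $f_t$ lie in $[0,L^2h_t)$ for every $t<j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) For $t\le j$, the children are congruent modulo $h_{t-1}/b_t$. By Lemma~\ref{lem:queue}(ii), this number is divisible by every prime born in the $\ell_{t-1}/10$ steps up to time $t-1$. So Lemma~\ref{lem:routes} applies. For $t>j$, it applies in the same way to the columns at time $j$ in one class modulo $\gcd(h_j,h_t)$, and we use Remark~\ref{rem:tree}. The last claim follows from \eqref{eq:N} and Theorem~\ref{thm:glp}.

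(ii) We use induction on $t$. Call the interval $[mh_{t-1},(m+1)h_{t-1})$ row $m$. Consider a column at time $t-1$ with mean $\mu\le2P^{-1/2}$. By Lemma~\ref{lem:bern}(d), it has a zero in row $0$ with probability $\mu(1+O(\mu))$, and a zero in row $m$ with probability at most $\mu^{m+1}$. A column at time $t$ meets each row in $h_{t-1}/h_t+O(1)$ positions. So each step adds a relative error $O(P^{-1/2})$.

For $j>0$, $N_j(c)$ is a sum of independent nonnegative integer variables of mean at most $2P^{-1/2}$. Its variance is thus at least $(1-o(1))\delta_j$. For $j=0$ it is binomial with $\tau\le1/2$.

(iii) The probability that two zeros share a default column before time $r$ is $O(\sum_{t<r}z^2/h_t)=O(z^{-8})$. By (ii) and Lemma~\ref{lem:bern}(d), overwhelmingly no column of $\mathcal R_r$ holds $L^2$ zeros before time $j$.
\end{proof}

\emph{In the rest of the paper, $N_t$, $Y_t$, $\varepsilon_t$ and $\rho_t$ refer to $\mathcal R_r$.} For $t\ge j$, statements (i)--(iv) of Lemma~\ref{lem:mono} remain true up to additive errors $o(1)$. Indeed, the two processes differ with probability $O(z^{-8})$, both have at most $Z$ zeros, $\E Z^4=O(z^4)$, and $h_t\le z^2$.

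For $s\ge j$, put
\[
F_s=\varepsilon_s\quad\text{if }s>j,\qquad F_j=Y_j/h_j .
\]
If $h_s=gM$, a \emph{sum of $F_s$ along $M$} is a sum
\[
\sum_{i=0}^{M-1}F_s(c+ig)=M\,\Pi_gF_s(c).
\]

\begin{Lemma}\label{lem:sparse}
Let $j\le s$ be close, let $u=s-j$, and let $M\mid h_s$. Suppose that all primes of $M$ are born by time $j-4u-1$. Suppose also that either they are all born by time $j-\ell_j/10$, or $M\ge h_j^{1/2}$. Then, overwhelmingly, all sums of $F_s$ along $M$ are at most $P^4\sqrt M$ in absolute value.
\end{Lemma}

\begin{proof}
By \eqref{eq:Y} and Lemma~\ref{lem:mono}(i), such a sum has expectation $O(1)$. If $u=0$, we replace the counts $N_j(c)$, $0\le c<h_j$, by $\min(N_j(c),P^3)$. Their means are $O(P^2)$, so the effect is negligible. We may thus assume that $|F_s|\le2P^3$.

Let $G=\gcd(h_j,h_s)$, a multiple of $M$. The term $F_s(x)$ is a function of the columns at time $j$ that are congruent to $x$ modulo $G$. There are at most $2P^{3u}$ of them. For the $M$ points $x$ of the sum, these classes are distinct, and they are all congruent modulo $G/M$.

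Let $F^{(i)}(x)$ be the same function evaluated in $\mathcal R_{j-i}$, and let $i_0=\min(4u+1,j-r)$. Then
\[
F_s=F^{(i_0)}+\sum_{i_0\le i<j-r}\Delta_i,\qquad \Delta_i=F^{(i+1)}-F^{(i)} .
\]
Every prime born in $(j-i_0,j]$ divides $G/M$. By Lemma~\ref{lem:routes}, the $M$ variables $F^{(i_0)}(x)$ are independent, and Bernstein's inequality applies to their sum.

Now consider $\Delta_i(x)$, where $i>4u$. It vanishes unless two zeros share a default column at time $j-i-1$ that is joined by a route to the class of $x$. There are at most $2P^{3u}(2PL^2)^{i+1}$ such columns. Each holds two zeros with probability at most $P^{-2i-1}$. Hence
\[
\Prob(\Delta_i(x)\ne0)\le\pi_i:=2(2L^2)^{i+1}P^{-i/4}.
\]

We split the points $x$ into $\chi_i$ sets, in each of which the $\Delta_i(x)$ depend on disjoint sets of input positions; this is the colouring method of \cite{Jan}. By the first part of Lemma~\ref{lem:routes}, a greedy colouring gives $\chi_i\le(5L^2)^{i+1}$. So $\chi_i\pi_i\le20L^4$.

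We also have $\chi_i\le\sqrt M$. In the first case of the hypothesis, the second part of Lemma~\ref{lem:routes} allows $\chi_i=1$. In the other case, $\chi_i\le(5L^2)^{10\ell_j}\le h_j^{1/4}$.

Apply Bernstein's inequality to each set, and then the Cauchy--Schwarz inequality. Overwhelmingly, $\sum_x\Delta_i(x)$ is within
\[
4P^3\bigl(L\sqrt{\chi_i\pi_iM}+L^2\chi_i\bigr)=O(L^3P^3\sqrt M)
\]
of its mean. There are at most $L$ values of $i$, and the lemma follows.
\end{proof}

\section{Renewal of randomness}\label{sec:renew}

\begin{Definition}
A time $p$ is \emph{$\lambda$-smooth} if the vector $(N_p(c))_{0\le c<h_p}$ is at negligible total variation distance from a vector $\nu+\xi$. Here $\nu$ is a random integer vector, and $\xi$ is independent of $\nu$ and has independent $\mathrm{Bin}(\lambda,1/2)$ coordinates.
\end{Definition}

The following proposition is the main step of the proof.

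\begin{Proposition}\label{prop:renew}
If a run of order $k$ begins at a time $t\ge j$, then the time at which it ends is $P^{9k+5}$-smooth.
\end{Proposition}

We first describe what happens after a smooth time.

\begin{Lemma}\label{lem:var}
Let $j\le p\le t$, with $p$ and $t$ close. Start the recursion \eqref{eq:N} from $N_p=\nu+\xi$ as above, and condition on $\nu$. Suppose that $\lambda P^{\eta_i-\eta_p}\ge P^5$ for $p\le i\le t$. Then, for these $i$, each $N_i(x)$ is a Bernoulli sum of variance at least $P^5/3$. For $i>p$, this remains true after deleting one term of \eqref{eq:N}.
\end{Lemma}

\begin{proof}
The terms are independent by Remark~\ref{rem:tree}, and they are Bernoulli sums by Theorem~\ref{thm:glp}. Let $\sigma_i$ be the least standard deviation at time $i$. Each term of $N_i(x)$ has standard deviation at least $\sigma_{i-1}/a_i-1/2$. By induction, this is $(1-O(P^{-1/2}))\,\sigma_{i-1}/a_i$. The product of the ratios $b_s/a_s^2$ over $p<s\le i$ is $(1+o(1))P^{\eta_i-\eta_p}$. So both variances are at least $(1-o(1))\lambda P^{\eta_i-\eta_p}$.
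\end{proof}

Since $a_{i+1}\le2P^2$, Lemma~\ref{lem:bern}(a) shows that these variables are uniform modulo $a_{i+1}$, up to a negligible error.

To prove the proposition, we leave a few coins unexamined, as in the sprinkling method for random graphs. We then follow them through the sorts.

\begin{proof}[Proof of Proposition~\ref{prop:renew}]
We use induction on the rounds, and distinguish two cases.

\emph{Case A.} The last opening run completed by time $t$ began at time $j$ or later. Its end $p$ is smooth by induction, and the hypothesis of Lemma~\ref{lem:var} holds on $[p,t]$. We start at time $p$ from $\nu+\xi$ and condition on $\nu$. Each column then contains $\lambda$ fair coins.

\emph{Case B.} Otherwise $j$ and $t$ belong to the same round, ends included. We start at time $r$. We regard each input letter as a $1$ with probability $1-2\tau$, and as a fair coin otherwise.

In both cases, until the end of the run, each column is assembled from independent \emph{sources}. At the starting time these are single letters. Afterwards they are its children, by Remark~\ref{rem:tree} or Lemma~\ref{lem:model}(i).

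\smallskip
\emph{Stars.} We hide some of the coins and write them as a letter $*$, with $0<*<1$. When a column receives two or more stars, we reveal them all before sorting it. Sorting a column with at most one star commutes with revealing that star. So the starred word gives the true word when its stars are revealed. Given the starred word, the hidden coins remain independent and fair. We may also reveal any star by a random decision that is independent of its value and of the other decisions.

We claim that we can arrange for each column, at each time $i\le t$, to receive an expected number
\[
\alpha_i=P^{-3}\,(1-1/L)^{i-t}\,h_t/h_i\le P^{-3}
\]
of stars. At the starting time we hide coins independently, with suitable probabilities. In Case B there are enough coins, because $t\ge j$ gives $\alpha_r\le\delta_r$.

Suppose that the claim holds at a time $i<t$, and fix a column $c$ at time $i+1$. It suffices to show that $c$ receives an expected number at least
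\begin{equation}\label{eq:goal}
\alpha_{i+1}=(1-1/L)\,\alpha_i\,h_i/h_{i+1}
\end{equation}
of stars, since the excess can be revealed.

Let $x\equiv c\pmod{h_{i+1}}$. Let $y$ be a place from which the column of $x$ may receive a star at time $i$, and let $\beta(y)$ be the probability that it does. Thus $\sum_y\beta(y)=\alpha_i$. Write $N_i(x)=X+X'$, where $X$ is the term of the source that contains $y$.

If there is a star at $y$ and we count it as a $1$, this term takes a value $w$ that depends only on $x$ and $y$. If no other source sends a star, the star lands at $x$ exactly when $w+X'=0$. Another source sends a star with probability at most $\alpha_i$. By independence, the expected number of stars received by $c$ is at least
\begin{equation}\label{eq:stars}
\sum_{x\equiv c}\ \sum_y\beta(y)\,\Prob(w+X'=0)\;-\;b_{i+1}\alpha_i^2 .
\end{equation}
The last term is at most $2\alpha_i$, while $h_i/h_{i+1}=(1+o(1))P$. To get \eqref{eq:goal}, we show that the double sum is at least $(1-P^{-1/10})\,\alpha_ih_i/h_{i+1}$.

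\smallskip
\emph{In Case A}, $X'$ is uniform modulo $a_{i+1}$ up to a negligible error. Each of the $b_{i+1}$ children of $c$ therefore contributes $\alpha_i/a_{i+1}$, up to a negligible error. This is what we need, as $b_{i+1}/a_{i+1}=h_i/h_{i+1}$.

\smallskip
\emph{Case B with $i<j$.} At these times we keep only the stars that land in $[0,h_i)$. For $0\le x<h_i$ we then have $w=0$, and $\Prob(X'=0)\ge1-2P^{-1/2}$ by Lemma~\ref{lem:model}(ii). There are at least $h_i/h_{i+1}-1$ such points $x\equiv c$.

\smallskip
\emph{Case B with $i=j$, where $j>0$ or $\tau\le P^{-1/2}$.} Here $X-w$ is the number of zeros sent by the source. It is a Bernoulli sum of mean at most $\mu=2P^{-1/2}$. Hence $\Prob(w+X'=-m)\le2\,\Prob(N_j(x)=-m)$ for all $m$, and Lemma~\ref{lem:bern}(d) gives
\[
\Prob(w+X'=0)\ge\Prob(N_j(x)=0)-2\sum_{m\ge1}\mu^m\,\Prob(N_j(x)=-m).
\]
We sum over $x$ and use Lemma~\ref{lem:mono}(iii).

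\smallskip
\emph{The rest of Case B.} Let $\sigma$ be the largest standard deviation of an $N_i(x)$. Let $\omega$ be the largest standard deviation of one of their terms, or $1$ if this is greater. We first show that
\begin{equation}\label{eq:spread}
\sigma\ge P^{1/5}\omega .
\end{equation}
If $i=j=0$ and $\tau>P^{-1/2}$, then $\omega=1$ and $\sigma^2\ge P^{1/2}/3$.

Let $i>j$. Letters of one sorted column are positively correlated, and the children are independent. So
\[
\Var N_i(x)\ge\sum_{y\equiv x\ (h_i)}\rho_{i-1}(y)(1-\rho_{i-1}(y)).
\]
Over one column at time $i-1$, the sum of $\rho_{i-1}(1-\rho_{i-1})$ equals $\frac12\E|N-N'|$, where $N,N'$ are independent copies of its count. Lemmas~\ref{lem:bern}(c) and~\ref{lem:mono}(iv) give
\[
\Var N_i(x)\ge\Omega(P)\,\min\bigl(1,\ \min_y\Var N_{i-1}(y)\bigr)-2 .
\]
By induction from Lemma~\ref{lem:model}(ii), $\Var N_i(x)=\Omega(P^{1/2})$. This proves \eqref{eq:spread} if $\omega\le10$. If $\omega>10$, then all the terms have standard deviation at least $\omega/2$ by Lemma~\ref{lem:mono}(ii). So $\sigma\ge\sqrt P\,\omega/2$, and \eqref{eq:spread} holds again.

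By Bernstein's inequality, the places $y$ with $|w-\E X|>3L^2\omega$ have negligible total weight $\beta$. For the others, Lemma~\ref{lem:bern}(b) applied to $X'$ gives
\[
\Prob(w+X'=0)=\Prob(N_i(x)=0)+O(L^2\omega/\sigma^2).
\]
We sum this over the $O(L\sigma P)$ points $x\equiv c$ with $|x-z|\le3L\sigma h_i$. The other points contribute negligibly to the sum in Lemma~\ref{lem:mono}(iii), by Lemma~\ref{lem:mono}(i) and Bernstein's inequality. The double sum in \eqref{eq:stars} is therefore at least
\[
\bigl(1-O(L^3P^{-1/5})\bigr)\,\alpha_i\,h_i/h_{i+1}.
\]
This proves the claim in all cases.

\smallskip
\emph{The run.} At time $t$, each column holds one star with probability at least $P^{-3}/2$. A column at the end of the run is the union of at least $P^{9(k+1)}$ independent columns of time $t$, and its count is the sum of theirs. Overwhelmingly, every such union contains at least $P^{9k+5}$ stars. We keep exactly that many hidden in each union and reveal the others. The hidden coins form $\xi$, and the rest of the word gives $\nu$.
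\end{proof}

\section{Cancellation of the errors}\label{sec:end}

We can now bound the terms of \eqref{eq:sum}. This is where the labels are used. They ensure that an error $\varepsilon_s$ disappears before it is summed along more than a few primes born after $p(s)$.

\begin{Lemma}\label{lem:final}
Let $j\le s\le t$, $g=\gcd(h_s,h_t)$ and $M=h_s/g$. Overwhelmingly, all sums of $F_s$ along $M$ are at most $K\sqrt M$ in absolute value.
\end{Lemma}

\begin{proof}
If $M'$ is obtained by deleting $O(\Lambda^2)$ primes from $M$, then a sum along $M$ splits into at most $K$ sums along $M'$. So we are free to delete that many primes.

Let $s>j$. By the last statement of Lemma~\ref{lem:rec}, the sums vanish unless $s$ is a mix and a prime born at $s$ divides $g$. Assume this, with $s$ in a copy of $S_k$, and put $p=p(s)$. The primes of $M$ were removed while that prime was present. So their labels are at most
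\[
v=s-200\cdot2^k\le p .
\]
By Lemma~\ref{lem:queue}(i), we may assume that they are all born by time $v$.

Suppose first that the run ending at $p$ began at time $j$ or later. Its order exceeds $k$, so by Proposition~\ref{prop:renew} the time $p$ is $\lambda$-smooth for some $\lambda\ge P^{9k+14}$. Replace $N_p$ by $\nu+\xi$ and condition on $\nu$. The points of a sum along $M$ are distinct modulo $M$, and $M\mid\gcd(h_p,h_s)$. By Remark~\ref{rem:tree}, the $M$ terms $\varepsilon_s(x)$ are independent. They are at most $P^3$ in absolute value. By \eqref{eq:p} and Lemma~\ref{lem:var}, each $N_{s-1}(x)$ is uniform modulo $a_s$ up to a negligible error, so the terms have negligible means. Bernstein's inequality gives the result.

Suppose now that this run began before $j$. Then $j$ and $s$ are close, and $p\le j+O(\Lambda)$. By \eqref{eq:p}, $u=s-j\le36\cdot2^k+O(\Lambda)$, and hence
\[
v=j+u-200\cdot2^k\le j-4u+O(\Lambda).
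\]
After deleting $O(\Lambda)$ more primes, all primes of $M$ are born by time $j-4u-1$. In the remaining case $s=j$, the same is true after deleting at most two primes.

It remains to check the other hypothesis of Lemma~\ref{lem:sparse} in these two cases. Suppose that $M$ contains a prime born after time $j-\ell_j/10$. Its label exceeds $j-\ell_j/8$. Before the deletions, $M$ therefore contained every prime of $h_s$ born by time $j-\ell_j/8$, and there are at least $0.7\,\ell_j$ of these. So $M\ge h_j^{1/2}$ after the deletions, and Lemma~\ref{lem:sparse} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
With probability $1-O(z^{-8})$, the event of Lemma~\ref{lem:model}(iii) holds, and so does the bound of Lemma~\ref{lem:final} for all $s$ and $t$. Assume this, and assume that $Z=z$. For $t<j$ the conclusion is part of Lemma~\ref{lem:model}(iii).

Let $t\ge j$, and consider the term $h_s\Pi_gF_s$ of \eqref{eq:sum}, where $g=\gcd(h_s,h_t)$. It vanishes if $g=1$, because $F_s$ has mean zero over a period. Otherwise, Lemmas~\ref{lem:final} and~\ref{lem:queue}(iii) give
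\[
|h_s\Pi_gF_s|\le g\,K\sqrt{h_s/g}=K\sqrt{g\,h_s}\le Kh_t .
\]
There are at most $L$ terms, so $|Y_t|\le Kh_t$. The first $1$ of every column of $f_t$ thus lies within $Kh_t$ of $z$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bre} B. Brejov\'a, \emph{Analyzing variants of Shellsort}, Inform. Process. Lett. 79 (2001), 223--227.

\bibitem{Dob} W. Dobosiewicz, \emph{An efficient variation of bubble sort}, Inform. Process. Lett. 11 (1980), 5--6.

\bibitem{DW} C. Du and Z. Wan, \emph{Shellsort with $O(n\log n)$ average-case complexity}, arXiv:2611.27671.

\bibitem{GLP} S. Ghosh, T. M. Liggett and R. Pemantle, \emph{Multivariate CLT follows from strong Rayleigh property}, Proc. ANALCO 2017; arXiv:1607.03036.

\bibitem{Goo} M. T. Goodrich, \emph{Randomized Shellsort: a simple data-oblivious sorting algorithm}, J. ACM 58 (2011); arXiv:0909.1037.

\bibitem{IS85} J. Incerpi and R. Sedgewick, \emph{Improved upper bounds on Shellsort}, J. Comput. System Sci. 31 (1985), 210--224.

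\bibitem{IS87} J. Incerpi and R. Sedgewick, \emph{Practical variations of Shellsort}, Inform. Process. Lett. 26 (1987), 37--43.

\bibitem{Jan} S. Janson, \emph{Large deviations for sums of partly dependent random variables}, Random Structures Algorithms 24 (2004), 234--248.

\bibitem{Knuth} D. E. Knuth, \emph{The Art of Computer Programming}, vol. 3, 2nd ed., Addison-Wesley, 1998.

\bibitem{LP} T. Leighton and C. G. Plaxton, \emph{Hypercubic sorting networks}, SIAM J. Comput. 27 (1998), 1--47.

\bibitem{PS} C. G. Plaxton and T. Suel, \emph{Lower bounds for Shellsort}, J. Algorithms 23 (1997), 221--240.

\bibitem{Poo} B. Poonen, \emph{The worst case in Shellsort and related algorithms}, J. Algorithms 15 (1993), 101--124.

\bibitem{Pratt} V. R. Pratt, \emph{Shellsort and sorting networks}, Technical Report STAN-CS-72-260, Stanford University, 1972.

\bibitem{RSW} Y. Rabani, A. Sinclair and R. Wanka, \emph{Local divergence of Markov chains and the analysis of iterative load-balancing schemes}, Proc. FOCS 1998.

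\bibitem{SS} T. Sauerwald and H. Sun, \emph{Tight bounds for randomized load balancing on arbitrary network topologies}, Proc. FOCS 2012; arXiv:1201.2715.

\bibitem{Sed} R. Sedgewick, \emph{Analysis of Shellsort and related algorithms}, Proc. ESA 1996, Lecture Notes in Comput. Sci. 1136, 1--11.

\end{thebibliography}

\end{document}
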